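\documentclass[12pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.2in]{geometry}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\hhat{{\hat h}}
\def\Acal{{\mathcal A}}
\def\Ccal{{\mathcal C}}
\def\Gcal{{\mathcal G}}
\def\Kcal{{\mathcal K}}
\def\Ocal{{\mathcal O}}
\def\Pcal{{\mathcal P}}
\def\Kbar{{\bar K}}
\def\Aut{\mathrm{Aut}}
\def\Gal{\mathrm{Gal}}
\def\GL{\mathrm{GL}}
\def\ab{\mathrm{ab}}
\def\cyc{\mathrm{cyc}}
\def\reg{\mathrm{reg}}
\def\nr{\mathrm{nr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}{Question}

\title[Abelian periodic points]{Abelian periodic points of\\ regular polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a regular polynomial automorphism of affine space over a number field $K$, in any dimension, has only finitely many periodic points of bounded degree over the maximal abelian extension of $K$. The same holds for points of sufficiently small canonical height. No hypothesis is made on ramification. The main geometric ingredient is a finiteness theorem for periodic correspondences on periodic subvarieties.
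\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $K$ and an algebraic closure $\Kbar$, and write $K^\cyc\subseteq K^\ab$ for the maximal cyclotomic and abelian extensions of $K$. Consider a polynomial automorphism
\[
f:\AA^N\to\AA^N
\]
defined over $K$, and put $d_+=\deg f$ and $d_-=\deg f^{-1}$. Following Sibony \cite{Sibony}, we call $f$ {\em regular} if $d_+\geq2$ and the homogeneous parts of top degree of $f$ and $f^{-1}$ have no common zero other than the origin. The basic examples are the H\'enon maps $(x,y)\mapsto(y,P(y)-cx)$, with $\deg P\geq2$ and $c\neq0$.

Kawaguchi \cite{Kawaguchi} and Lee \cite{Lee} attach to such a map a canonical height $\hhat:\AA^N(\Kbar)\to[0,\infty)$, whose construction is recalled in \S\ref{DynSect}. It differs from the Weil height by a bounded function, and it vanishes exactly at the periodic points. In particular, $f$ has finitely many periodic points over each number field. Northcott's theorem gives no information over infinite extensions, and one is led to the following problem.

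\begin{ques}\label{MainQuestion}
Does a regular automorphism over $K$ have only finitely many periodic points in $\AA^N(K^\ab)$? Is $\hhat$ bounded away from zero on the remaining points of $\AA^N(K^\ab)$?
\end{ques}

For the Weil height, a gap over $K^\ab$ was found by Amoroso-Dvornicich \cite{AD} and Amoroso-Zannier \cite{AZ}. The dynamical results closest to Question \ref{MainQuestion} are these.
\begin{itemize}
\item[(a)] A polynomial in one variable with infinitely many preperiodic points in $K^\cyc$ is conjugate to a power or signed Chebyshev map, by Dvornicich-Zannier \cite{DZ}. Ji-Xie-Zhang \cite{JXZ} extended their method to affine space, and showed that the periodic points of a regular automorphism over $K^\cyc$ are not Zariski dense. These proofs rest on Loxton's theorem on sums of roots of unity, which is special to cyclotomic fields.
\item[(b)] Ferraguti-Pagano \cite{FP} proved a gap over $K^\ab$ for the canonical height of every rational map on $\PP^1$ of degree at least two, and determined the maps with infinitely many abelian preperiodic points.
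\item[(c)] Ji-Song-Xie \cite{JSX} classified the polarized endomorphisms having an abelian backward orbit. They also proved a structure theorem for generic sequences of small abelian points with respect to a nef adelic line bundle, assuming that the sequence has bounded ramification at all but finitely many places.
\end{itemize}

Our main theorem answers both parts of Question \ref{MainQuestion} in every dimension. It applies to a class of fields modeled on the one studied by Amoroso-David-Zannier \cite{ADZ}. Call a Galois extension $L/K$ {\em admissible} if it has an intermediate field $L_0$ such that $\Gal(L/L_0)$ is central in $\Gal(L/K)$, and such that $L_0$ has finite local degree over infinitely many places of $K$. Taking $L_0=K$ shows that $K^\ab/K$ is admissible.

\begin{thm}\label{MainThm}
Let $f$ be a regular automorphism of $\AA^N$ over a number field $K$, and let $L=K^\ab$, or more generally let $L/K$ be admissible. For every $D\geq1$ there is $\epsilon>0$ such that the set
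\[
\{x\in\AA^N(\Kbar)\mid [L(x):L]\leq D,\ \hhat(x)<\epsilon\}
\]
is finite. In particular, $f$ has only finitely many periodic points of degree at most $D$ over $L$.
\end{thm}

The table below places this statement among the earlier results on periodic points.

\medskip
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & over $K^\cyc$ & over $K^\ab$\\
\hline
\begin{tabular}{c}non-special maps\\ of $\PP^1$\end{tabular} & finite \cite{DZ}, \cite{FP} & finite \cite{FP}\\
\hline
\begin{tabular}{c}regular automorphisms\\ of $\AA^N$\end{tabular} & not Zariski dense \cite{JXZ} & finite (Theorem \ref{MainThm})\\
\hline
\end{tabular}
\end{center}
\medskip

The arithmetic part of the proof plays non-Archimedean equidistribution against a local condition shared by all conjugates of an abelian point, a technique used in dimension one by Looper \cite{Looper} and Leung-Petsche \cite{LP}. We apply it to pairs $(x,\sigma x)$, where $\sigma$ is a Frobenius or inertia element, as is done in \cite{FP} and \cite{JSX}. The outcome is a correspondence of the following kind.

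Let $V\subseteq\AA^N$ be an irreducible $f$-periodic subvariety, and let $e\geq1$ be an integer. An {\em $e$-correspondence} on $V$ is an irreducible subvariety $C\subseteq V\times V$ which is periodic for $f\times f$, which dominates $V$ by the first projection, and on whose closure in $\PP^N\times\PP^N$ the line bundle $\Ocal(e,-1)$ is numerically trivial. Frobenius elements give rise to correspondences with $e\geq2$, and inertia elements to correspondences with $e=1$. Most of our work goes into the following geometric result, which disposes of both.

\begin{thm}\label{CorrThm}
Let $f$ be a regular automorphism of $\AA^N$ over $\CC$, and let $V$ be an irreducible periodic subvariety of positive dimension. Then $V$ carries only finitely many $1$-correspondences, and no $e$-correspondence with $e\geq2$.
\end{thm}

We show that such correspondences are unramified in codimension one, so that they lift to automorphisms of a universal cover of $V$. The automorphisms of this cover which preserve the Green functions of $f$ form a Lie group, and we prove that it contains the fundamental group with finite index. This step uses a theorem of Cadorel-Deng-Yamanoi \cite{CDY} on linear representations of fundamental groups.

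Regularity cannot be dropped from Theorem \ref{MainThm}. The automorphism $(x,y,z)\mapsto(y,z,yz-x)$ of $\AA^3$ has the periodic point
\[
(\zeta+\zeta^{-1},\ \xi+\xi^{-1},\ \zeta\xi+\zeta^{-1}\xi^{-1})
\]
for every pair of roots of unity $\zeta,\xi$. The degrees of its iterates grow like powers of the golden ratio, which is an algebraic unit. For a regular automorphism the growth rates are the integers $d_\pm\geq2$, and our proof uses repeatedly that these are not absolute values of algebraic units.

Theorem \ref{MainThm} also shows that the Galois groups of periodic points become far from abelian. For $x\in\AA^N(\Kbar)$, let $H_x$ be the Galois group over $K$ of the normal closure of $K(x)$, and let $Z(H_x)$ be its center.

\begin{thm}\label{GaloisThm}
Let $f$ be a regular automorphism of $\AA^N$ over $K$, or a polynomial automorphism of $\AA^2$ over $K$ with dynamical degree greater than one. For every $T\geq1$, all but finitely many periodic points $x$ have the following two properties: the orbit of $x$ under the commutator subgroup of $H_x$ has more than $T$ elements, and $H_x/Z(H_x)$ has exponent greater than $T$.
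\end{thm}

\section{The dynamics of regular automorphisms}\label{DynSect}

Let $f$ be a regular automorphism of $\AA^N$ over $K$. Note that $d_-\geq2$, and that the product $f\times\dots\times f$ is again regular. For a place $v$ of $K$, write $\|x\|=\max_i|x_i|_v$ on $\CC_v^N$. The following lemma is due to Sibony \cite{Sibony}, Kawaguchi \cite{Kawaguchi} and Lee \cite{Lee}; we include a short proof. Its Archimedean part holds, with the same proof, for any regular automorphism over $\CC$.

\begin{lem}\label{GreenLemma}
The limits $G_v^\pm(x)=\lim_{n\to\infty}d_\pm^{-n}\log^+\|f^{\pm n}(x)\|$ exist. Put $G_v=\max(G_v^+,G_v^-)$.
\begin{itemize}
\item[{\bf (a)}] We have $G_v^+\circ f=d_+G_v^+$ and $G_v^-\circ f=d_-^{-1}G_v^-$.
\item[{\bf (b)}] We have $|G_v(x)-\log^+\|x\||\leq c_v$, where $c_v=0$ for all but finitely many $v$.
\item[{\bf (c)}] The functions $G_v^\pm$ are continuous, and the $G_v$ define a semipositive adelic metric on $\Ocal_{\PP^N}(1)$, which is a uniform limit of roots of pullbacks of Weil metrics.
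\end{itemize}
\end{lem}

\begin{proof}
There are constants $c'_v\geq0$, almost all zero, with $\log^+\|f^{\pm1}(x)\|\leq d_\pm\log^+\|x\|+c'_v$. The sequences $d_\pm^{-n}(\log^+\|f^{\pm n}(x)\|+c'_v)$ are therefore nonincreasing. This gives the existence of the limits, part {\bf (a)}, and the upper bound in {\bf (b)}.

By regularity and the Nullstellensatz, there are $R_v\geq1$, almost all equal to $1$, such that $\|x\|>R_v$ implies
\[
\|f(x)\|\geq R_v^{-1}\|x\|^{d_+}\qquad\text{or}\qquad\|f^{-1}(x)\|\geq R_v^{-1}\|x\|^{d_-}.
\]
Suppose the first alternative holds at $x$. Then $\|f(x)\|>\|x\|$, so the second alternative fails at $f(x)$. Thus the first holds along the whole forward orbit, and $G_v^+(x)\geq\log\|x\|-\log R_v$. The other case is symmetric, and {\bf (b)} follows.

By {\bf (a)} and {\bf (b)}, the function
\begin{equation}\label{Approx}
\max\bigl(d_+^{-n}\log^+\|f^n(x)\|,\ d_-^{-n}\log^+\|f^{-n}(x)\|\bigr)
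\end{equation}
differs from $G_v(x)$ by at most $2^{-n}c_v$. Consider the constant $1$, the $d_-^n$-th powers of the coordinates of $f^n$, and the $d_+^n$-th powers of the coordinates of $f^{-n}$. Homogenized in degree $(d_+d_-)^n$, these polynomials have no common zero, by {\bf (b)}. So (\ref{Approx}) is a root of the pullback of the Weil metric under a morphism $\PP^N\to\PP^{2N}$. This proves the assertion about $G_v$. Finally, $G_v^\pm$ is the limit of $d_\pm^{-n}G_v\circ f^{\pm n}$, uniformly on bounded sets.
\end{proof}

We define $\hhat$ to be the absolute height associated to this metric. Thus $\hhat(x)$ is a weighted sum, over the places $v$, of the averages of $G_v$ on the conjugates of $x$. It is Galois invariant and satisfies $\hhat(f^{\pm1}(x))\leq d_\pm\hhat(x)$.

A sequence in an irreducible variety is {\em generic} if each proper closed subset contains only finitely many of its terms. The next lemma is a version of one in \cite[\S2]{FP}.

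\begin{lem}\label{CoreLemma}
Let $F$ be an iterate of $f$, and let $\Pcal\subseteq\AA^N(\Kbar)$ satisfy $F(\Pcal)=\Pcal$. The Zariski closure of $\{x\in\Pcal\mid\hhat(x)<\epsilon\}$ is a fixed set $Z(\Pcal)$ for all small $\epsilon>0$. Each irreducible component of $Z(\Pcal)$ of positive dimension is periodic, and contains a generic sequence of points of $\Pcal$ with $\hhat\to0$.
\end{lem}

\begin{proof}
The closures decrease with $\epsilon$, so they stabilize. Since $F^{\pm1}$ multiply heights by at most a constant, $F(Z(\Pcal))=Z(\Pcal)$, and $F$ permutes the components. A generic sequence exists because a variety over $\Kbar$ has only countably many closed subsets.
\end{proof}

For the rest of this section and the next we work over $\CC$. By a {\em H\'enon variety} we mean a normal irreducible affine variety $W$ of dimension $k\geq1$, with an automorphism $g$ and a finite morphism $\iota:W\to\AA^N$, such that $\iota\circ g=f^m\circ\iota$ for some regular automorphism $f$ and some $m\geq1$. The normalization of a periodic subvariety of positive dimension is an example. We may always replace $g$ by an iterate. Put
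\[
a=d_+^m,\qquad b=d_-^m,
\]
and write $G^\pm$ and $G$ for the pullbacks to $W$ of the complex Green functions. The function $G$ is continuous, plurisubharmonic and proper.

For $n\in\ZZ$, let $\Delta_n$ be the pullback of the hyperplane at infinity under $\iota\circ g^n$. We regard these as divisors on a smooth projective birational model of $W$ on which the finitely many maps under consideration are morphisms. They are nef and big. Intersection numbers do not depend on the model, and are invariant under pullback by $g$. For $j\geq0$ we have
\begin{equation}\label{DivisorIneq}
\Delta_{n+j}\leq a^j\Delta_n,\qquad\Delta_{n-j}\leq b^j\Delta_n,\qquad\Delta_0\leq a^{-j}\Delta_j+b^{-j}\Delta_{-j}.
\end{equation}
The first two inequalities are clear. The third follows by comparing orders of poles, since (\ref{Approx}) is $\log^+\|x\|+O(1)$.

Given a rational map $h$ from $W$ to a projective space, put
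\[
\deg h=h^*\Ocal(1)\cdot\Delta_0^{k-1},\qquad\rho_\pm(h)=\limsup_{n\to\infty}\,\bigl(\deg(h\circ g^{\pm n})\bigr)^{1/n}.
\]
For $W=\AA^N$, the relation in part {\bf (a)} below is due to Sibony \cite{Sibony}.

\begin{lem}\label{DegreeLemma}
Let $W$ be a H\'enon variety of dimension $k$.
\begin{itemize}
\item[{\bf (a)}] There is an integer $s$ with $0<s<k$ and $a^s=b^{k-s}$.
\item[{\bf (b)}] No hypersurface of $W$ is periodic.
\item[{\bf (c)}] If $h$ is not constant, then $\rho_+(h)=a$ or $\rho_-(h)=b$.
\end{itemize}
\end{lem}

\begin{proof}
{\bf (a)} Put $\delta=\Delta_0^k=\Delta_n^k>0$ and $t_j=a^jb^{-(k-j)}$. Intersection numbers of nef divisors are monotone, so (\ref{DivisorIneq}) gives
\[
\delta\leq\sum_{j=0}^k\binom kj a^{-nj}b^{-n(k-j)}\,\Delta_n^j\cdot\Delta_{-n}^{k-j}\leq\delta\sum_{j=0}^k\binom kj\min(t_j,t_j^{-1})^n.
\]
In the second step we used $\Delta_n\leq a^{2n}\Delta_{-n}$ and $\Delta_{-n}\leq b^{2n}\Delta_n$. Letting $n\to\infty$ shows that some $t_s$ equals $1$, and then $0<s<k$.

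{\bf (b)} Part {\bf (a)} says that $k\geq2$ and that $k\theta$ is an integer, where $\theta=\log d_-/\log(d_+d_-)$. The normalization of a periodic prime divisor would be a H\'enon variety for the same map $f$, so $(k-1)\theta$ would also be an integer. This is impossible because $0<\theta<1$.

{\bf (c)} Put $A=h^*\Ocal(1)$ and $e_n=\deg(h\circ g^n)=A\cdot\Delta_{-n}^{k-1}$. Since $\Delta_0$ is big, $c\Delta_0-A$ is linearly equivalent to an effective divisor for some $c$. Hence $e_n\leq c\delta a^n$ and $e_{-n}\leq c\delta b^n$ for $n\geq0$, so that $\rho_+(h)\leq a$ and $\rho_-(h)\leq b$.

In the other direction, $e_0>0$ because $h$ is not constant, and
\[
e_0\leq\sum_{j=0}^{k-1}\binom{k-1}j a^{-nj}b^{-n(k-1-j)}\,A\cdot\Delta_n^j\cdot\Delta_{-n}^{k-1-j}.
\]
Use $\Delta_n\leq a^{2n}\Delta_{-n}$ in the terms with $j<s$, and $\Delta_{-n}\leq b^{2n}\Delta_n$ in the others. Since $a^s=b^{k-s}$, we obtain
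\[
e_0\leq2^{k-1}\max(a^{-n}e_n,\ b^{-n}e_{-n}).
\]
So the two bounds on $\rho_\pm(h)$ cannot both be strict.
\end{proof}

We shall combine this with an elementary observation:
\begin{equation}\label{UnitFact}
\text{\em no eigenvalue of a matrix in $\GL_r(\ZZ)$ has absolute value $a$ or $b$.}
\end{equation}
Indeed, if $\lambda$ is such an eigenvalue then $|\lambda|^2=\lambda\bar\lambda$ is an algebraic unit.

\begin{lem}\label{NoFactorLemma}
Let $W$ be a H\'enon variety.
\begin{itemize}
\item[{\bf (a)}] If $h$ is a rational map from $W$ to a projective space, and $h\circ g=M\circ h$ for a projective linear automorphism $M$, then $h$ is constant.
\item[{\bf (b)}] A smooth projective model of $W$ has trivial Albanese variety.
\item[{\bf (c)}] If $U\subseteq W$ is a nonempty $g$-invariant Zariski open set, then $\Ocal(U)^\times=\CC^\times$.
\end{itemize}
\end{lem}

\begin{proof}
{\bf (a)} The degree of $h\circ g^n$ does not depend on $n$, so Lemma \ref{DegreeLemma} {\bf (c)} applies.

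{\bf (b)} Suppose the Albanese variety is not trivial, and let $h$ be the Albanese map followed by a projective embedding. The map $g$ induces an automorphism of the Albanese variety, and hence an automorphism $M$ of its N\'eron-Severi lattice. We have $\deg(h\circ g^n)=\ell(M^nA)$ for an ample class $A$ and a linear form $\ell$. This is a nonzero linear recurrence sequence, so $\rho_\pm(h)$ is the absolute value of an eigenvalue of $M^{\pm1}$. By (\ref{UnitFact}), this contradicts Lemma \ref{DegreeLemma} {\bf (c)}.

{\bf (c)} The group $\Lambda=\Ocal(U)^\times/\CC^\times$ is free of finite rank, and $g$ acts on it by an automorphism $M$. Let $\overline W$ be the normalization in $\CC(W)$ of the projective closure of $\iota(W)$. For $h\in\Lambda$, the number $2\deg h$ is the sum of the degrees of the zero and polar divisors of $h$ on $\overline W$. Thus $\deg$ is the restriction of a norm on $\Lambda\otimes\mathbb R$. For nontrivial $h$, the number $\rho_\pm(h)$ is again the absolute value of an eigenvalue of $M^{\pm1}$, giving the same contradiction.
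\end{proof}

\section{A result on periodic correspondences}

This section contains the proof of Theorem \ref{CorrThm}. We begin with the fundamental group of the smooth locus $W_\reg$ of a H\'enon variety, for which we need the following result.

\begin{thm}[Cadorel-Deng-Yamanoi {\cite[Corollary B]{CDY}}]\label{CDYThm}
Let $U_0$ be a smooth complex quasi-projective variety whose fundamental group has a Zariski dense representation in a nontrivial connected semisimple complex algebraic group. Then there are a connected finite \'etale cover $U\to U_0$, a proper birational morphism $U'\to U$, and a dominant morphism from $U'$ to a quasi-projective variety of log general type and positive dimension.
\end{thm}

Note that every connected finite \'etale cover $U\to W_\reg$ is an invariant open subset of another H\'enon variety. Indeed, $\pi_1(W_\reg)$ is finitely generated, so it has finitely many subgroups of each index. Hence an iterate of $g$ lifts to $U$, and then to the normalization $W'$ of $W$ in $\CC(U)$.

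\begin{prop}\label{LinearProp}
If $W$ is a H\'enon variety, then every representation $\pi_1(W_\reg)\to\GL_n(\CC)$ has finite image.
\end{prop}

\begin{proof}
Suppose first that the image is not virtually solvable. A subgroup of finite index then has a Zariski dense representation in a nontrivial connected semisimple group. Let $U\to W_\reg$ be the cover provided by Theorem \ref{CDYThm}, and lift an iterate of $g$ to it. Choose a smooth compactification $\overline U$ with normal crossings boundary $B$, and put
\[
E_r=H^0\bigl(\overline U,\Omega^1_{\overline U}(\log B)^{\otimes r}\bigr).
\]
These finite-dimensional spaces are independent of $\overline U$, functorial for morphisms, and unchanged by proper birational morphisms \cite[Chapter 11]{Iitaka}. In particular $g$ acts linearly on $E_r$. Pulling back logarithmic pluricanonical forms from the variety of log general type, we find for some $r$ two nonzero elements $\omega_1,\omega_2\in E_r$ with $\omega_1=\varphi\omega_2$, where $\varphi$ is a nonconstant rational function.

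The rule $x\mapsto\{\omega\in E_r\mid\omega(x)=0\}$ defines an equivariant rational map to a Grassmannian. By Lemma \ref{NoFactorLemma} {\bf (a)} it is constant. Its value consists of tensors vanishing on a dense set, so it is the zero subspace. But at a general point $x$ it contains $\omega_1-\varphi(x)\omega_2\neq0$, a contradiction.

Suppose next that the image is infinite and virtually solvable. Being finitely generated, it has a subgroup of finite index with infinite abelianization. So some connected finite \'etale cover $U$ has $H^1(U,\QQ)\neq0$. By Lemma \ref{NoFactorLemma} {\bf (b)} we have $H^1(\overline U,\QQ)=0$. The residue sequence then gives a nonzero divisor supported on $B$ whose class in $H^2(\overline U,\QQ)$ is zero. Since $\mathrm{Pic}^0(\overline U)=0$, a multiple of this divisor is principal. This produces a nonconstant unit on $U$, contrary to Lemma \ref{NoFactorLemma} {\bf (c)}.
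\end{proof}

\begin{prop}\label{CompactProp}
If $W$ is a H\'enon variety, then the group $\Kcal$ of holomorphic automorphisms of $W_\reg$ preserving both $G^+$ and $G^-$ is finite.
\end{prop}

\begin{proof}
For an integer $r\geq0$, let $A_r$ be the space of holomorphic functions $P$ on $W_\reg$ with $\sup|P|e^{-rG}<\infty$. By Lemma \ref{GreenLemma} {\bf (b)} and normality, these are the sections of $r\Delta_0$ on the projective variety $\overline W$. So $A_r$ has finite dimension, and $\bigcup_rA_r=\Ocal(W)$. The group $\Kcal$ preserves each $A_r$ and its norm. Taking $r$ so large that $A_r$ generates $\Ocal(W)$, we see that $\Kcal$ consists of algebraic automorphisms of $W$ and is a compact subgroup of $\GL(A_r)$. It is normalized by $g$.

Suppose that its identity component $\Kcal^0$ is not trivial. Then an iterate of $g$ normalizes a nontrivial torus $T\subseteq\Kcal^0$. If the center of $\Kcal^0$ has positive dimension, take its identity component. Otherwise $\Kcal^0$ is semisimple, an iterate of $g$ acts on it as conjugation by one of its elements, and we take a maximal torus containing that element. Replace $g$ by this iterate.

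The action of $T$ grades $\Ocal(W)$ by characters, so it extends to an algebraic action of the complex torus $T_\CC$. There is an automorphism $M$ of the lattice of cocharacters $\nu$ such that
\[
g(\nu(t)x)=(M\nu)(t)\,g(x)\qquad(t\in\CC^\times,\ x\in W).
\]
The coordinates of $\iota$ are finite sums of eigenfunctions. Hence, for a suitable norm on this lattice,
\begin{equation}\label{TorusGrowth}
G(\nu(t)x)\leq\|\nu\|\cdot\bigl|\log|t|\bigr|+O_x(1).
\end{equation}

Let $P\in A_r$ be a nonzero eigenfunction with character $\chi$, let $n\geq0$, and choose $x$ with $P(g^n(x))\neq0$. Since $G\circ g^n\leq a^nG$, we have
\[
|t|^{\langle\chi,M^n\nu\rangle}|P(g^n(x))|=|P(g^n(\nu(t)x))|\ll\exp\bigl(ra^nG(\nu(t)x)\bigr).
\]
Letting $t$ tend to $0$ and $\infty$ gives $|\langle\chi,M^n\nu\rangle|\leq ra^n\|\nu\|$. These characters $\chi$ span the character space, because $T$ acts faithfully on $A_r$. So $M$ has spectral radius at most $a$. Likewise $M^{-1}$ has spectral radius at most $b$. By (\ref{UnitFact}), both inequalities are strict.

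On the other hand $G=\max(a^{-n}G\circ g^n,\,b^{-n}G\circ g^{-n})$, so (\ref{TorusGrowth}) gives
\[
G(\nu(t)x)\leq\max\bigl(a^{-n}\|M^n\nu\|,\ b^{-n}\|M^{-n}\nu\|\bigr)\cdot\bigl|\log|t|\bigr|+O_{x,n}(1).
\]
The maximum tends to zero as $n\to\infty$. The coordinates of $\iota(\nu(t)x)$ are Laurent polynomials in $t$, so they must be constant. As $\iota$ is finite, $T$ acts trivially, a contradiction.
\end{proof}

We next construct a space to which correspondences lift as automorphisms. Call a finite surjective morphism $\pi:C\to W$ of normal irreducible varieties {\em quasi-\'etale} if it is unramified in codimension one. By purity of the branch locus, it is then \'etale over $W_\reg$. Such a map can send smooth points to singular ones, so the universal cover of $W_\reg$ has to be slightly enlarged.

Let $W^\circ\supseteq W_\reg$ be the open set, in the complex topology, where $W$ has at worst quotient singularities. Locally it has the form $\mathbb B/H$, where $\mathbb B$ is a ball and $H$ is a finite linear group acting freely in codimension one. The connected covers of the smooth locus of $\mathbb B/H$ extend uniquely to the normal spaces $\mathbb B/H'$, with $H'\subseteq H$; see Prill \cite{Prill}. Filling in the universal cover of $W_\reg$ in this way, we obtain a connected normal complex space $Y=Y(W)$ and a holomorphic map
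\[
u:Y\to W^\circ
\]
with discrete fibers. The group $\Gamma=\pi_1(W_\reg)$ acts faithfully on $Y$, with quotient $W^\circ$.

\begin{lem}\label{LiftLemma}
If $\pi:C\to W$ is quasi-\'etale, there is an isomorphism $Y(C)\to Y(W)$ over $\pi$. It carries $\pi_1(C_\reg)$ onto a subgroup of index $\deg\pi$ in $\Gamma$.
\end{lem}

\begin{proof}
We first check that $C^\circ=\pi^{-1}(W^\circ)$. The inclusion $\supseteq$ follows from the description of covers of $\mathbb B/H$. Conversely, if $c\in C^\circ$, then the germ of $W$ at $\pi(c)$ has a quasi-\'etale cover by a smooth germ. The Galois closure of this cover is quasi-\'etale over the smooth germ, and so is isomorphic to it by purity. Thus $\pi(c)\in W^\circ$.

The complement of $\pi^{-1}(W_\reg)$ in $C_\reg$ has codimension at least two, so these two manifolds have the same fundamental group. It follows that $Y(C)$ and $Y(W)$ both restrict over $W_\reg$ to its universal cover. By the uniqueness of the local extensions, they are isomorphic.
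\end{proof}

The next proposition is the main step in the proof of Theorem \ref{CorrThm}.

\begin{prop}\label{IndexProp}
Let $W$ be a H\'enon variety, and let $\Gcal$ be the group of holomorphic automorphisms of $Y$ preserving both $G^+\circ u$ and $G^-\circ u$. Then $\Gamma$ has finite index in $\Gcal$.
\end{prop}

\begin{proof}
Give $\Gcal$ the compact-open topology.

\medskip
{\bf Step 1:} We show that, for each compact connected set $B\subseteq Y$, the set
\[
\Gcal_B=\{\gamma\in\Gcal\mid\gamma(B)\cap B\neq\emptyset\}
\]
is compact. For large $c$, let $Y_c$ be the connected component of $\{G\circ u<c\}$ containing $B$. These sets exhaust $Y$, and each is preserved by the elements of $\Gcal_B$.

The space $Y_c$ is Kobayashi hyperbolic. Indeed, $\psi=\iota\circ u$ maps it to a ball in $\CC^N$ with discrete fibers. Given $y\neq y'$, choose a relatively compact neighborhood of $y$ which omits $y'$ and whose boundary misses $\psi^{-1}(\psi(y))$. Every chain of discs from $y$ to $y'$ meets this boundary, and since $\psi$ decreases distances, the length of the chain is bounded below.

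The automorphism group of a connected hyperbolic complex space acts properly \cite[\S5.4]{Kobayashi}. Applying this to each $Y_c$ and taking a diagonal subsequence, we see that $\Gcal_B$ is compact. In particular $\Gcal$ is locally compact. It acts faithfully by diffeomorphisms on the connected manifold $Y_\reg$, so it is a Lie group by the theorem of Bochner-Montgomery \cite{BM}.

\medskip
{\bf Step 2:} We show that $\Gcal$ is discrete. By Proposition \ref{LinearProp}, the adjoint representation of $\Gamma$ on the Lie algebra of $\Gcal$ has a kernel $\Gamma'$ of finite index. The identity component $\Gcal^0$ commutes with $\Gamma'$. It therefore acts on $Y/\Gamma'=(W')^\circ$, where $W'\to W$ is the quasi-\'etale cover associated to $\Gamma'$. This action preserves $W'_\reg$ and the functions $G^\pm$. Since $W'$ is a H\'enon variety and $\Gcal^0$ is connected, Proposition \ref{CompactProp} shows that the action is trivial. The orbits of $\Gcal^0$ thus lie in the discrete fibers of $u$, and $\Gcal^0$ is trivial. Consequently each set $\Gcal_B$ is finite.

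\medskip
{\bf Step 3:} Suppose there are infinitely many distinct cosets $\Gamma\gamma_n$ in $\Gcal$. The Monge-Amp\`ere measure $(dd^cG)^k$ gives no mass to proper analytic subsets, and has total mass $\Delta_0^k>0$ on $W_\reg$; see \cite{BT}. Choose a coordinate ball $B_0\subseteq u^{-1}(W_\reg)$ on which $(dd^c(G\circ u))^k$ is not zero. The maps $u\circ\gamma_n:B_0\to W$ are locally bounded because $G$ is proper. By Montel's theorem we may assume that they converge to a holomorphic map $h:B_0\to W$, and then $G\circ h=G\circ u$.

If $h(B_0)$ were contained in the singular locus of $W$, then $h$ would have constant rank less than $k$ outside a proper analytic subset. There $G\circ h$ would depend locally on fewer than $k$ coordinates, and its Monge-Amp\`ere measure would vanish on $B_0$. So there is $y\in B_0$ with $h(y)\in W_\reg$.

After discarding finitely many terms and changing each $\gamma_n$ within its coset, we may assume that all the points $\gamma_n(y)$ lie in one closed coordinate ball $B$. The infinitely many elements $\gamma_n\gamma_1^{-1}$ then belong to $\Gcal_B$, which contradicts Step 2.
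\end{proof}

\begin{proof}[Proof of Theorem \ref{CorrThm}]
Let $W$ be the normalization of $V$, and put $k=\dim V$. Let $C$ be an $e$-correspondence. Its normalization $C'$ is a H\'enon variety for $f\times f$. On a resolution of the closure of $C$, let $D_1$ and $D_2$ be the pullbacks of the hyperplane at infinity under the two projections.

The divisor $eD_1-D_2$ is numerically trivial. By Lemma \ref{NoFactorLemma} {\bf (b)}, a positive multiple of it is the divisor of a rational function. This function is a unit on $C'$, so it is constant by Lemma \ref{NoFactorLemma} {\bf (c)}. Hence $D_2=eD_1$, which means that
\begin{equation}\label{Comparable}
\log^+\|y\|=e\log^+\|x\|+O(1)\qquad\text{for }(x,y)\in C.
\end{equation}
Both projections are therefore proper, hence finite. Since the first is dominant, they induce finite surjective morphisms $p_1,p_2:C'\to W$. Comparing $D_1^k$ with $D_2^k$ gives
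\begin{equation}\label{DegreeRatio}
\deg p_2=e^k\deg p_1.
\end{equation}
Applying (\ref{Comparable}) along the orbits of an iterate of $f\times f$ preserving $C$, we also obtain $G^\pm\circ p_2=e\,G^\pm\circ p_1$.

The branch divisors of $p_1$ and $p_2$ are periodic, so they are empty by Lemma \ref{DegreeLemma} {\bf (b)}. Lemma \ref{LiftLemma} provides isomorphisms $\phi_i:Y(C')\to Y$ over $p_i$, carrying $\pi_1(C'_\reg)$ onto subgroups $\Gamma_i$ of index $\deg p_i$ in $\Gamma$. The automorphism $\gamma=\phi_2\circ\phi_1^{-1}$ satisfies
\[
G^\pm\circ u\circ\gamma=e\,G^\pm\circ u,\qquad\gamma\Gamma_1\gamma^{-1}=\Gamma_2.
\]
The first identity shows that $\gamma$ normalizes $\Gcal$. So $\Gamma_1$ and $\Gamma_2$ have the same index in $\Gcal$, and this index is finite by Proposition \ref{IndexProp}. Thus $\deg p_1=\deg p_2$, and (\ref{DegreeRatio}) forces $e=1$.

When $e=1$ we have $\gamma\in\Gcal$, and $C$ is the closure of the image of $(u,u\circ\gamma)$ in $V\times V$. This depends only on the coset $\Gamma\gamma$, so there are at most $[\Gcal:\Gamma]$ possibilities for $C$.
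\end{proof}

\section{The proof of Theorem \ref{MainThm}}

The local input is the following form of the congruences of Amoroso-Dvornicich \cite{AD} and Amoroso-Zannier \cite{AZ}, \cite{AZ2}.

\begin{lem}\label{LocalLemma}
Let $k$ be a finite extension of $\QQ_p$, with residue field of size $q$ and uniformizer $\varpi$, and put $\rho=|\varpi|^{1/(q-1)}<1$. For every finite abelian extension $E/k$ there are $e\in\{1,q\}$ and $\sigma\in\Gal(E/k)$, with $\sigma\neq1$ if $e=1$, such that
\begin{equation}\label{Congruence}
|\sigma(z)-z^e|\leq\rho\max(1,|z|)^{e+1}\qquad\text{for all }z\in E.
\end{equation}
\end{lem}

\begin{proof}
It suffices to treat $|z|\leq1$, since the remaining case follows by considering $1/z$. If $E/k$ is unramified, take $e=q$ and let $\sigma$ be the Frobenius element.

Otherwise, local class field theory gives $E\subseteq k^\nr(\lambda_n)$, where $\lambda_n$ is a primitive $\varpi^n$-torsion point of a Lubin-Tate formal group. Take $n\geq1$ minimal. Some automorphism $\sigma$ of $k^\nr(\lambda_n)$ over $k^\nr(\lambda_{n-1})$ is then nontrivial on $E$. It translates $\lambda_n$ by a $\varpi$-torsion point of the formal group, so $|\sigma(\lambda_n)-\lambda_n|\leq\rho$. As $\lambda_n$ generates the ring of integers over that of $k^\nr$, inequality (\ref{Congruence}) holds with $e=1$.
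\end{proof}

We also need Yuan's equidistribution theorem \cite[Theorem 3.1]{Yuan}. Let $X$ be a geometrically irreducible projective variety over a number field, with an ample line bundle carrying a semipositive adelic metric. The theorem states that, if the heights of a generic sequence tend to the normalized height of $X$, then at each place the Galois orbits of the sequence equidistribute on the Berkovich space of $X$, with respect to the normalized Chambert-Loir measure. Suppose the metric at a finite place comes from an ample line bundle on a projective model. Then this measure is supported on finitely many points, and their reductions are exactly the generic points of the special fiber \cite{CL}.

Let $S$ be a finite group of permutations of the coordinates of $\AA^N$ which commutes with $f$. Let $s=(s_1,\dots,s_r)$ be the list of coefficients of
\[
\prod_{w\in S}\Bigl(T_0+\sum_{i=1}^NT_i\,(wx)_i\Bigr),
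\]
viewed as a polynomial in the $T_i$. The $s_j$ are polynomials in $x$ with integer coefficients. By unique factorization, over any field we have $s(x)=s(y)$ if and only if $y\in Sx$. For an admissible extension $L/K$, put
\[
\Acal=\{x\in\AA^N(\Kbar)\mid s(x)\in L^r\}.
\]
The field $K(s(x))$ is the field of definition of the set $Sx$. It is unchanged when $x$ is replaced by $f(x)$, so $f(\Acal)=\Acal$.

\begin{prop}\label{ReductionProp}
Let $V$ be a geometrically irreducible periodic subvariety of positive dimension, defined over $K$, which contains a generic sequence of points of $\Acal$ with $\hhat\to0$. Let $v$ be a finite place of $K$ such that
\begin{itemize}
\item[{\bf (A)}] $L_0$ has finite local degree over $v$, and
\item[{\bf (B)}] $G_v(x)=\log^+\|x\|$ for all $x\in\CC_v^N$.
\end{itemize}
Fix an embedding $\Kbar\subseteq\CC_v$. Then for some $e\geq1$ there is an $e$-correspondence $C$ on $V$, defined over $\Kbar$, such that
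\begin{equation}\label{Tube}
|s_j(y)-s_j(x)^e|_v<1\qquad(1\leq j\leq r)
\end{equation}
for all $(x,y)\in C(\Kbar)$ with $\|x\|\leq1$ and $\|y\|\leq1$. If $e=1$, then $s(y)-s(x)$ does not vanish identically on $C$.
\end{prop}

\begin{proof}
{\bf Step 1:} We construct $C$. Let $k$ be the closure of $L_0$ in $\CC_v$, which is a local field by {\bf (A)}, and let $q$ and $\rho$ be as in Lemma \ref{LocalLemma}. For $x\in\Acal\cap V$, let $K_x\subseteq L$ be the normal closure of $K(s(x))$ over $K$. The extension $K_xk/k$ is abelian, so the lemma provides $e$ and $\sigma$. Extend $\sigma$ to $\bar k$, and restrict it to $\Kbar$. Since it fixes $L_0$, its image in $\Gal(L/K)$ is central.

Put $y=\sigma(x)\in V$. For every $\tau\in\Gal(\Kbar/K)$ we have $s(\tau y)=\sigma(s(\tau x))$, and therefore
\begin{equation}\label{AllConjugates}
|s_j(\tau y)-s_j(\tau x)^e|_v\leq\rho\max(1,|s_j(\tau x)|_v)^{e+1}.
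\end{equation}
If $e=1$ then $s(y)\neq s(x)$. Otherwise the central element $\sigma$ would fix every conjugate of $s(x)$, and would be trivial on $K_xk$.

For $e\in\{1,q\}$, let $\Pcal_e$ be the set of all pairs $(x,\sigma(x))$ obtainable in this way. Let $F$ be an iterate of $f$ preserving $V$. Since $K_{F(x)}=K_x$, both sets are invariant under $F\times F$. Apply Lemma \ref{CoreLemma} to $f\times f$. As $\hhat(y)=\hhat(x)$, the set $Z(\Pcal_1)\cup Z(\Pcal_q)$ dominates $V$ by the first projection. Choose $e$ and an irreducible component $C$ of $Z(\Pcal_e)$ dominating $V$. Then $C$ is periodic, and contains a generic sequence $(x_n,y_n)\in\Pcal_e$ with $\hhat(x_n)+\hhat(y_n)\to0$. In particular, the last assertion of the proposition holds.

\medskip
{\bf Step 2:} We determine the reduction of $C$. Let $K'$ be a finite extension of $K$ over which $C$ is defined, with the place $v'$ induced by the embedding. Let $\overline C$ be the closure of $C$ in $\PP^N\times\PP^N$, and let $\Ccal$ be its closure over the valuation ring of $v'$. Metrize $\Ocal(1,1)$ by using Lemma \ref{GreenLemma} on both factors. The height of $\overline C$ is nonnegative by part {\bf (c)} of that lemma. It is at most the essential minimum by Zhang's inequality \cite{Zhang}, so it is zero. Yuan's theorem thus applies to $(x_n,y_n)$, and by {\bf (B)} the metric at $v'$ comes from $\Ccal$.

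Fix $\eta>0$. All the local Green functions are nonnegative, so the proportion of conjugates of $(x_n,y_n)$ over $K'$ with norm greater than $1+\eta$ tends to zero. The other conjugates satisfy (\ref{AllConjugates}). Letting first $n\to\infty$ and then $\eta\to0$, we find that the limit measure is supported on the closed set
\[
\|x\|\leq1,\qquad\|y\|\leq1,\qquad|s_j(y)-s_j(x)^e|\leq\rho\quad(1\leq j\leq r).
\]

Consequently each generic point of the special fiber of $\Ccal$ lies in $\AA^N\times\AA^N$ and satisfies $s_j(y)=s_j(x)^e$. This proves (\ref{Tube}). Let $\Phi$ be the endomorphism of $\PP^N$ raising the coordinates to the power $e$. In the residue characteristic we have $s_j(x)^e=s_j(\Phi(x))$. So the special fiber is contained in the union of the graphs of the morphisms $w\circ\Phi$, for $w\in S$. The line bundle $\Ocal(e,-1)$ is trivial on each of these graphs. Degrees on curves are preserved by specialization, so $\Ocal(e,-1)$ is numerically trivial on $\overline C$. Thus $C$ is an $e$-correspondence.
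\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Suppose the theorem is false. After decreasing $D$, there is a sequence of distinct points of degree exactly $D$ over $L$ whose heights tend to zero. List the $D$ conjugates over $L$ of each of them as a point of $(\AA^N)^D$. Replace $f$ by its $D$-fold product, and let $S$ be the symmetric group permuting the $D$ factors. The canonical height of a tuple is at most the sum of the heights of its entries. So $\Acal$ contains a sequence of distinct points with $\hhat\to0$.

By Lemma \ref{CoreLemma}, the set $Z(\Acal)$ has a periodic component $V$ of positive dimension, containing a generic sequence of points of $\Acal$ with $\hhat\to0$. We may assume that $V$ is defined over $K$. Indeed, if $K'/K$ is finite then $LK'/K'$ is admissible, with intermediate field $L_0K'$, and this change only enlarges $\Acal$.

Embed $\Kbar$ in $\CC$. By Theorem \ref{CorrThm}, there are finitely many $1$-correspondences on $V$. On each one which is defined over $\Kbar$ and on which $s(y)-s(x)$ is not identically zero, choose an algebraic point $(x,y)$ and an index $j$ with $s_j(y)\neq s_j(x)$. For all but finitely many places $v$, and every embedding $\Kbar\subseteq\CC_v$ over $K$, all the chosen points are integral and satisfy $|s_j(y)-s_j(x)|_v=1$.

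Condition {\bf (B)} also excludes only finitely many places, while condition {\bf (A)} holds at infinitely many. Choose a finite place meeting all these requirements, and let $C$ be the $e$-correspondence given by Proposition \ref{ReductionProp}. Theorem \ref{CorrThm} shows that $e=1$. But then the point chosen on $C$ violates (\ref{Tube}).
\end{proof}

\section{Galois groups of periodic points}

\begin{proof}[Proof of Theorem \ref{GaloisThm}]
A polynomial automorphism of $\AA^2$ with dynamical degree greater than one is conjugate, over a finite extension of $K$, to a composition of H\'enon maps, and such a composition is regular; see Friedland-Milnor \cite{FM}. Admissibility is preserved by finite extension of the base field. So in both cases of the theorem, $f$ has only finitely many periodic points of bounded degree over any admissible extension of $K$.

The orbit of $x$ under the commutator subgroup of $H_x$ has $[K^\ab(x):K^\ab]$ elements. The first property therefore follows from Theorem \ref{MainThm} with $L=K^\ab$.

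For the second, consider all finite Galois extensions $E/K$ whose group $H$ is such that $H/Z(H)$ has exponent at most $T$. Let $L$ be the compositum of the fields $E$, and let $L_0$ be the compositum of the fields $E^{Z(H)}$. An element of $\Gal(L/L_0)$ is central on each $E$, hence on $L$. The group $\Gal(L_0/K)$ has finite exponent, so $L_0$ has finite local degrees by a theorem of Checcoli \cite{Checcoli}. Thus $L/K$ is admissible, and only finitely many periodic points are defined over $L$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADZ} F. Amoroso, S. David and U. Zannier, {\em On fields with Property (B)}, Proc. Amer. Math. Soc. {\bf 142} (2014), 1893--1910.

\bibitem{AD} F. Amoroso and R. Dvornicich, {\em A lower bound for the height in abelian extensions}, J. Number Theory {\bf 80} (2000), 260--272.

\bibitem{AZ} F. Amoroso and U. Zannier, {\em A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 29} (2000), 711--727.

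\bibitem{AZ2} F. Amoroso and U. Zannier, {\em A uniform relative Dobrowolski's lower bound over abelian extensions}, Bull. Lond. Math. Soc. {\bf 42} (2010), 489--498.

\bibitem{BT} E. Bedford and B. A. Taylor, {\em A new capacity for plurisubharmonic functions}, Acta Math. {\bf 149} (1982), 1--40.

\bibitem{BM} S. Bochner and D. Montgomery, {\em Locally compact groups of differentiable transformations}, Ann. of Math. (2) {\bf 47} (1946), 639--653.

\bibitem{CDY} B. Cadorel, Y. Deng and K. Yamanoi, {\em Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

\bibitem{CL} A. Chambert-Loir, {\em Mesures et \'equidistribution sur les espaces de Berkovich}, J. Reine Angew. Math. {\bf 595} (2006), 215--235.

\bibitem{Checcoli} S. Checcoli, {\em Fields of algebraic numbers with bounded local degrees and their properties}, Trans. Amer. Math. Soc. {\bf 365} (2013), 2223--2240.

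\bibitem{DZ} R. Dvornicich and U. Zannier, {\em Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. {\bf 139} (2007), 527--554.

\bibitem{FP} A. Ferraguti and C. Pagano, {\em $K^{\mathrm{ab}}$ has the Bogomolov property for canonical heights}, arXiv:2609.24938.

\bibitem{FM} S. Friedland and J. Milnor, {\em Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems {\bf 9} (1989), 67--99.

\bibitem{Iitaka} S. Iitaka, {\em Algebraic geometry}, Graduate Texts in Mathematics 76, Springer, 1982.

\bibitem{JSX} Z. Ji, J. Song and J. Xie, {\em Exceptional maps and abelian points in backward orbits}, arXiv:2609.24701.

\bibitem{JXZ} Z. Ji, J. Xie and G.-R. Zhang, {\em Cyclotomic integral points for affine dynamics}, preprint, 2025.

\bibitem{Kawaguchi} S. Kawaguchi, {\em Local and global canonical height functions for affine space regular automorphisms}, Algebra Number Theory {\bf 7} (2013), 1225--1252.

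\bibitem{Kobayashi} S. Kobayashi, {\em Hyperbolic complex spaces}, Grundlehren der mathematischen Wissenschaften 318, Springer, 1998.

\bibitem{Lee} C. G. Lee, {\em The equidistribution of small points for strongly regular pairs of polynomial maps}, Math. Z. {\bf 275} (2013), 1047--1072.

\bibitem{LP} C. Leung and C. Petsche, {\em Non-abelian arboreal Galois groups associated to PCF rational maps}, arXiv preprint, 2024.

\bibitem{Looper} N. Looper, {\em A Bogomolov property for the canonical height of maps with superattracting periodic points}, arXiv preprint, 2021.

\bibitem{Prill} D. Prill, {\em Local classification of quotients of complex manifolds by discontinuous groups}, Duke Math. J. {\bf 34} (1967), 375--386.

\bibitem{Sibony} N. Sibony, {\em Dynamique des applications rationnelles de $\mathbf P^k$}, Panor. Synth\`eses {\bf 8}, Soc. Math. France, 1999, 97--185.

\bibitem{Yuan} X. Yuan, {\em Big line bundles over arithmetic varieties}, Invent. Math. {\bf 173} (2008), 603--649.

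\bibitem{Zhang} S. Zhang, {\em Small points and adelic metrics}, J. Algebraic Geom. {\bf 4} (1995), 281--300.

\end{thebibliography}

\end{document}
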